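\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\caL}{\mathcal L}
\newcommand{\caO}{\mathcal O}
\newcommand{\ff}{\mathfrak f}
\newcommand{\hh}{\mathfrak h}
\newcommand{\nn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{open}{Open question}
\numberwithin{equation}{section}

\begin{document}

\title[The exact domain of determinacy]{Null chords and the exact domain of determinacy of generic wave operators}
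\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper computes the domain of determinacy of a generic wave operator. Fix any smooth globally hyperbolic metric in two or more space dimensions. We prove that for a residual set of smooth real potentials, and for all compact sets $K$ at once, the values of solutions near $K$ determine them exactly on a geometric hull of $K$. The hull is generated by three operations: finite speed, homotopy of timelike arcs, and filling in null geodesic segments whose two ends are already known. The first two are those of John's global Holmgren theorem. We show that they are available with no analyticity of the metric, although Holmgren uniqueness fails for special smooth potentials. The third is not a consequence of John's theorem, and is false for d'Alembert's equation. A construction of smooth solutions with prescribed zeros shows that there is no fourth.
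\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper finds the exact set on which a solution of a generic wave equation is determined by its values near a compact set. Throughout, $(\caL,g)$ is a smooth globally hyperbolic spacetime of dimension $1+d$, with $d\ge2$ and signature $-1,1,\dots,1$. A {\bf wave operator} is a second-order operator $P$ with smooth real coefficients and principal part $g^{ij}\partial_i\partial_j$. Write $p(\eta)=g^*(\eta,\eta)=g^{ij}\eta_i\eta_j$. The operators on $\R^{1+d}$ studied by Le Rousseau and Rauch \cite{LR} are examples, and the next definition is theirs.

\begin{definition}
For open $\caO\subset\caL$, {\bf the domain of determinacy} $Z_\caO$ is the largest open set on which all $u\in H^2_{loc}(\caL)$ with $Pu=0$ and $u|_\caO=0$ vanish. For an arbitrary set $K$, $Z_K$ is the intersection of the $Z_\caO$ over all open $\caO\supset K$.
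\end{definition}

{\bf Lower bounds.} John's global Holmgren theorem \cite{John} carries zeros along deformations of noncharacteristic hypersurfaces. Spacelike hypersurfaces give sharp finite speed \cite{JMR}. By \cite{LR}, timelike hypersurfaces reach the same points as homotopies of timelike arcs. Closing a set under both processes gives the envelope of Strohmaier \cite{Strohmaier}, which goes back to the timelike tube theorem of Borchers and Araki \cite{Borchers,Araki}; see also \cite{SW}.

These bounds need local uniqueness across timelike hypersurfaces. That is known for coefficients analytic in time \cite{Robbiano,Tataru,H97,RZ}, and at strongly pseudoconvex hypersurfaces \cite{H63}. It fails for some smooth complex potentials \cite{Alinhac,AB}. Liao, L\"u and Zhang \cite{LLZ} recently showed that it also fails for some smooth real ones, settling a question raised in \cite{LR}.

\medskip
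{\bf Upper bounds.} Less is known in this direction. For a timelike arc $\gamma$, the obvious guess for $Z_\gamma$ is the double cone, that is, the intersection of the future of its first point with the past of its last. Assuming local uniqueness, \cite{LR} confirms the guess for short arcs. For long arcs, their examples with doldrums (regions of very low speed) show that $Z_\gamma$ can miss part of the double cone, and can stick out of it.

Two questions remain. Which set is $Z_K$? Does John's method find all of it? For generic operators we answer the first, and the answer to the second is no.

\medskip
{\bf Three ways to propagate zeros.}

\begin{definition}
Suppose that $\caO\subset\caL$ is open.
\begin{enumerate}
\item[\bf(i)] $\ff\caO$ is the set of points $q$ such that every inextendible causal curve through $q$ meets $\caO$.
\item[\bf(ii)] A {\bf timelike homotopy} is a path $(\gamma_\sigma)_{0\le\sigma\le1}$ of compact $C^1$ timelike arcs that is continuous in the $C^1$ topology. $\hh\caO$ is the union of the timelike homotopies for which $\gamma_0$ and the endpoints of all $\gamma_\sigma$ lie in $\caO$.
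\item[\bf(iii)] A {\bf null chord} of $\caO$ is a null geodesic segment with both endpoints in $\caO$. $\nn\caO$ is the union of the null chords of $\caO$.
\end{enumerate}
An open set $\Omega$ is {\bf saturated} when $\ff\Omega=\hh\Omega=\nn\Omega=\Omega$. The {\bf hull} $\widehat K$ of a set $K$ is the intersection of the saturated sets containing $K$.
\end{definition}

The hull depends only on the conformal class of $g$. The hull of an open set is obtained by iterating the three operations; see Lemma \ref{lem:basic}.

Fix an arbitrary wave operator $P_0$. A statement holds for {\bf generic} $V$ when it holds for all $V$ in a residual, hence dense, subset of the Fr\'echet space $C^\infty(\caL;\R)$.

\begin{theorem}[\bf Hull Theorem]\label{thm:hull}
For generic $V$, the operator $P=P_0+V$ has the following properties.
\begin{enumerate}
\item[\bf(i)] If $u\in\mathcal D'(\caL)$ and $Pu=0$, then $\caL\setminus\supp u$ is saturated.
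\item[\bf(ii)] If $\Omega$ is saturated and $\caO\Subset\Omega$ is open, there is a smooth solution of $Pu=0$ with $u=0$ on $\caO$ and $\supp u\supset\caL\setminus\Omega$.
\item[\bf(iii)] $Z_K=\widehat K$ for every compact $K\subset\caL$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) characterize the supports of solutions, up to an arbitrarily small enlargement. Part (i) rests on two local uniqueness theorems.

\begin{theorem}[\bf Generic Holmgren Theorem]\label{thm:holmgren}
For generic $V$, the following holds for $P=P_0+V$. Suppose that $u$ is a distribution with $Pu=0$ near a point $q$, and that $\rho$ is a real $C^1$ function with $p(d\rho(q))\ne0$. If $u=0$ on $\{\rho>\rho(q)\}$ near $q$, then $u=0$ near $q$.
\end{theorem}

The metric is arbitrary here, and it is not perturbed. So for every smooth metric, the potentials that defeat Holmgren's theorem form a meager set.

\begin{theorem}[\bf Null Chord Theorem]\label{thm:chord}
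For generic $V$, the following holds for $P=P_0+V$. Suppose that $u$ is a distribution with $Pu=0$ near a compact null geodesic segment. If $u=0$ near both endpoints, then $u=0$ near the whole segment.
\end{theorem}

The reason is that a generic potential scatters. Where $u\neq 0$ it emits waves of very high frequency along the segment, and these would be seen at one end or the other.

Part (ii) of the Hull Theorem requires a result in Lorentzian geometry. It identifies the set reached by iterated timelike homotopies as the smallest globally hyperbolic open set containing the given one.

\begin{theorem}\label{thm:GH}
An open set $\Omega\subset\caL$ satisfies $\hh\Omega=\Omega$ if and only if each of its components is a globally hyperbolic spacetime in its own right.
\end{theorem}

\begin{example}\label{ex:special}
No formula involving only $g$ gives $Z_K$ for all $P$. For d'Alembert's operator on $\R^{1+3}$, both inclusions in $Z_K=\widehat K$ fail.

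{\bf 1.} Suppose that $K$ consists of two points on a null line. Then $\widehat K$ contains the segment between them. Thin plane waves crossing the segment show that no interior point of it belongs to $Z_K$. In particular, the Null Chord Theorem does not follow from Holmgren uniqueness.

{\bf 2.} Suppose that $K=\{t=0,\ |x|=1\}$. The sets $|t|+||x|-1|<\eps$ are saturated for small $\eps$, so $\widehat K=K$. Huygens' principle puts the point $t=1$, $x=0$ in $Z_K$. The Hull Theorem says that a generic operator has no such lacunas.

{\bf 3.} Compactness of $K$ cannot simply be dropped. The set $\caO$ of points not causally related to a point $q$ is saturated. An $H^2_{loc}$ solution vanishing there has Cauchy data supported at $q$, so $Z_\caO=\caL$ for every $P$. For open $\caO\Subset\caL$ the Hull Theorem gives $\widehat\caO\subset Z_\caO\subset\widehat{\overline\caO}$.
\end{example}

{\bf Double cones.} The Hull Theorem settles the case of timelike arcs of any length. Generically, finite speed is the only way in which $Z_\gamma$ can leave the double cone.

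\begin{corollary}\label{cor:arcs}
Suppose that $P$ is as in Theorem \ref{thm:hull} and $\gamma$ is a compact timelike arc.
\begin{enumerate}
\item[\bf(i)] $Z_\gamma=\widehat\gamma\subset\ff\mathbb D$ for every open double cone $\mathbb D\supset\gamma$.
\item[\bf(ii)] If $g=-dt^2+\mathsf g$ with $\mathsf g$ a complete time independent Riemannian metric, and $\gamma=[-T,T]\times\{x_0\}$, then, in terms of closed $\mathsf g$-balls,
\[
Z_\gamma=\{(t,x):\ \overline B(x,|t|)\subset\overline B(x_0,T)\}.
\]
\end{enumerate}
\end{corollary}

Part (ii) covers the metric of the second doldrums example of \cite{LR}. The results also hold for wave equations with no potential at all.

\begin{corollary}\label{cor:conformal}
For a residual set of $\omega\in C^\infty(\caL;\R)$, the conclusions of Theorems \ref{thm:hull}, \ref{thm:holmgren} and \ref{thm:chord} hold for the Laplace--Beltrami operator of $e^{2\omega}g$.
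\end{corollary}

\begin{open}
For a static metric, what is $Z_K$ when $V$ is generic among time independent potentials? The perturbations used below depend on time, so our proof does not decide this.
\end{open}

{\bf Methods and their sources.} A small change of potential has a large effect when it multiplies a huge solution of the transposed equation. Baire's theorem turns this remark into uniqueness theorems.

For Theorem \ref{thm:holmgren}, the huge solution is a sum of modes with complex phases, each concentrated on a hypersurface. Such modes come from H\"ormander's necessary conditions for Carleman estimates \cite{H63}. Stacking them in layers is the method of the counterexamples \cite{Alinhac,AB}, used here to prove uniqueness. The zeros of a real wave are an obstacle to keeping the potential real. That obstacle is also met in \cite{LLZ}, and we treat it differently. The duality in Section \ref{sec:converse} is in the spirit of the solvability theory of Duistermaat and H\"ormander \cite{DH}.

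\medskip
{\bf Outline.} Section \ref{sec:geometry} contains the geometry. Section \ref{sec:holmgren} defines the residual set and proves the Generic Holmgren Theorem. Section \ref{sec:chords} proves the Null Chord Theorem. Section \ref{sec:converse} constructs solutions with prescribed zeros. Section \ref{sec:end} assembles the Hull Theorem and its corollaries. Appendix \ref{app} fixes notation and states the standard facts, (A1)--(A4), on which the proofs rely.

\section{Saturated sets and global hyperbolicity}\label{sec:geometry}

Write $\caL=\R_t\times\Sigma_x$ as in (A1). A set is {\bf causally convex} when it contains every causal arc whose endpoints it contains.

\begin{lemma}\label{lem:basic}
Suppose that $\caO$ is open.
\begin{enumerate}
\item[\bf(i)] The sets $\ff\caO$, $\hh\caO$, $\nn\caO$ are open and contain $\caO$. The hull $\widehat\caO$ equals $\cup_k(\ff\hh\nn)^k\caO$, and is open and saturated.
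\item[\bf(ii)] If $\caO$ is causally convex, then $\ff\caO$ is saturated.
\item[\bf(iii)] If $P$ is any wave operator, $Pu=0$ on $\caL$, and $\caO=\caL\setminus\supp u$, then $\ff\caO=\caO$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The complement of $\ff\caO$ is the union of the inextendible causal curves that miss $\caO$. It is closed by (A2). A timelike homotopy with initial arc and endpoints in $\caO$ keeps these properties under diffeomorphisms $C^1$-close to the identity, so $\hh\caO$ is open. A null chord remains one when a point on it and the direction there are moved slightly, so $\nn\caO$ is open.

The three operations are monotone. They commute with increasing unions, by compactness for $\hh$ and $\nn$, and by (A2) for $\ff$. The formula for $\widehat\caO$ follows.

(ii) The description of the complement shows that $\ff\ff\caO=\ff\caO$. It remains to prove that $\ff\caO$ is causally convex, since such sets are fixed by $\hh$ and $\nn$. Suppose that a future causal arc from $a\in\ff\caO$ to $b\in\ff\caO$ passes through $q\notin\ff\caO$. Choose an inextendible causal curve $c$ through $q$ that misses $\caO$. Follow $c$ up to $q$, then the arc up to $b$, and continue to the future. This curve meets $\caO$, necessarily in $J^+(q)$. Similarly $\caO$ meets $J^-(q)$. Causal convexity gives $q\in\caO$, a contradiction.

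(iii) If $q\in\supp u$, finite speed implies that $\supp u$ meets $J^+(q)\cup J^-(q)$ on every time slice. Iterating with time step $1/k$ gives a causal curve through $q$ that lies in $\supp u$ at all times $t(q)+j/k$, $j\in\mathbb Z$. By (A2), a limit of these curves lies in $\supp u$.
\end{proof}

The next lemma is the tube argument of \cite{Strohmaier,LR}. The short proof is included for completeness.

\begin{lemma}\label{lem:tube}
Suppose that $\Omega$ is open and $F=\caL\setminus\Omega$. Suppose that no $C^1$ function $\rho$ has a local extremum on $F$ at a point where $p(d\rho)>0$. Then $\hh\Omega=\Omega$.
\end{lemma}

\begin{proof}
Consider a timelike homotopy with initial arc and endpoints in $\Omega$. Write $\gamma_\sigma$ as $(t,x_\sigma(t))$, $t\in I_\sigma$. Using a complete Riemannian metric on $\Sigma$, set $\rho_\sigma(t,x)=\dist(x,x_\sigma(t))$ for $t\in I_\sigma$.

Where $\rho_\sigma$ is small and positive, $d\rho_\sigma$ is nonzero and annihilates $(1,v)$, with $v$ the parallel transport of $\dot x_\sigma(t)$ to $x$. By compactness there is an $r>0$, independent of $\sigma$, so that $(1,v)$ is timelike where $0<\rho_\sigma<r$. There $p(d\rho_\sigma)>0$. Decrease $r$ so that the two ends of each tube $\{\rho_\sigma\le r\}$ lie in $\Omega$.

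The hypothesis now shows that $\inf_F\rho_\sigma\notin\,]0,r[$. Thus $\gamma_\sigma\subset\Omega$ implies $\{\rho_\sigma<r\}\subset\Omega$. The set of $\sigma$ with $\gamma_\sigma\subset\Omega$ is therefore closed. It is also open and contains $0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:GH}]
Suppose that the components of $\Omega$ are globally hyperbolic. Consider a timelike homotopy with initial arc and endpoints in $\Omega$. The endpoints form a compact set $C$ in one component. The arcs $\gamma_\sigma$ that lie in $\Omega$ all lie in $J^+_\Omega(C)\cap J^-_\Omega(C)$, a compact subset of $\Omega$. So the set of such $\sigma$ is closed as well as open, and $\hh\Omega=\Omega$.

Conversely suppose that $\hh\Omega=\Omega$. Strong causality is inherited from $\caL$. We must prove that $J_\Omega^+(a)\cap J_\Omega^-(b)$ is compact. By (A2) it suffices to prove that it has compact closure in $\Omega$. Choose $a'\in I^-_\Omega(a)$ and $b'\in I^+_\Omega(b)$. Every point of the set is a limit of points on smooth timelike arcs in $\Omega$ from $a'$ to $b'$. These arcs lie in a compact subset of $\caL$. We find $r>0$ so that, for an auxiliary Riemannian metric, the $r$-ball about any point $\gamma(t_0)$ of any such arc $\gamma(t)=(t,x(t))$ lies in $\Omega$.

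\medskip
{\bf Step 1. Make the arc uniformly timelike.} With $\mathsf g_t$ from (A1), $|\dot x|_{\mathsf g_t}<1$. There is a $k_0$, independent of $\gamma$, so that $|\dot x|_{\mathsf g_{t+\tau}}\le1+k_0|\tau|$ for $|\tau|\le1$. Set $k=k_0+1$ and
\[
\gamma_\eps(t)=\big(t+\eps\sinh k(t-t_0),\ x(t)\big).
\]
This arc passes through $\gamma(t_0)$. For small $\eps>0$ its speed is at most
\[
\frac{1+k_0\eps\,|\sinh k(t-t_0)|}{1+k\eps\cosh k(t-t_0)}\ \le\ 1-\frac{\eps}{1+k\eps}.
\]
There is an $\eps_0>0$, independent of $\gamma$ and $t_0$, so that for $\eps\le\eps_0$ this bound holds and the endpoints stay in a fixed compact subset of $\Omega$. Then $\gamma_{\eps_0}\subset\hh\Omega=\Omega$.

\medskip
{\bf Step 2. Move it.} The tangent directions of all the arcs $\gamma_{\eps_0}$ lie in one compact set of timelike directions. So all diffeomorphisms in a fixed $C^1$-neighborhood of the identity map them to timelike arcs with endpoints in $\Omega$. Isotopies within that neighborhood carry $\gamma(t_0)$ to every point of a ball of fixed radius $r$. That ball lies in $\hh\Omega=\Omega$.
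\end{proof}

\section{Stable operators and Holmgren's theorem}\label{sec:holmgren}

\subsection{The residual set}

Fix a countable base $\mathscr B$ of relatively compact open subsets of $\caL$ that is closed under finite unions. For $B\in\mathscr B$, denote by $H^{-n}(B)$ the dual of $C_c^\infty(B)$ with a Sobolev norm $\|\cdot\|_n$ of order $n$. For $A,B\in\mathscr B$ with $A\subset B$, $n\in\mathbb N$, and $\psi\in C_c^\infty(B)$, define $m(P)=m_{A,B,n,\psi}(P)$ by
\begin{equation}\label{eq:m}
m(P)=\sup\big\{|\la u,\psi\ra|:\ \|u\|_{H^{-n}(B)}\le1,\ \ Pu=0\text{ on }B,\ \ u=0\text{ on }A\big\}.
\end{equation}

\begin{definition}
A wave operator $P$ is {\bf stable} when, for all $A,B,n,\psi$, one has $m(P+W)\to m(P)$ as $W\to0$ in $C^\infty(\caL;\R)$.
\end{definition}

\begin{lemma}\label{lem:baire}
For generic $V$, both $P_0+V$ and its transpose $P_0^t+V$ are stable.
\end{lemma}

\begin{proof}
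Suppose that $V_j\to V$ and that $u_j$ is admissible in \eqref{eq:m} for $P_0+V_j$. Any weak limit of the $u_j$ is admissible for $P_0+V$. So $V\mapsto m(P_0+V)$ is upper semicontinuous. By Baire's theorem it is continuous at the points of a residual set.

Replacing $\psi$ by $\psi'$ changes $m$ by at most $\|\psi-\psi'\|_n$, so countably many $\psi$ suffice. Intersect the countably many residual sets obtained for $P_0$ and for $P_0^t$.
\end{proof}

\begin{remark}
Since $m$ depends only on the coefficients in $B$, the lemma also holds in the space of potentials on $\R^{1+d}$ with all derivatives bounded, as used in \cite{LR}. So do all our results.
\end{remark}

A distribution defined near $\overline B$ belongs to some $H^{-n}(B)$. Stability therefore gives the following criterion.

\begin{lemma}\label{lem:criterion}
Suppose that $P$ is stable, $Pu=0$ near $\overline B$, and $u=0$ on $A$. Suppose that for each $n$ there are real $W_j\to0$ in $C^\infty(\caL)$ with $m_{A,B,n,\psi}(P+W_j)\to0$. Then $\la u,\psi\ra=0$.
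\end{lemma}

We prove Theorems \ref{thm:holmgren} and \ref{thm:chord} for every stable $P$.

\subsection{A sideways Cauchy problem}

The lateral Cauchy problem is in general not solvable for smooth coefficients. The next proposition solves it approximately after a small real change of the potential.

\begin{proposition}\label{prop:sideways}
Suppose that $P$ is any wave operator, and $\rho$ is smooth and real with $\rho(q)=0$ and $p(d\rho(q))>0$. Then $q$ has a neighborhood $X$ with the following property. For $\eps>0$ and real $\psi\in C_c^\infty(X\cap\{\rho>-\eps\})$, there are real $w_\lambda,W_\lambda\in C^\infty(X)$, defined for large $\lambda$, with
\[
(P+W_\lambda)w_\lambda=\psi\quad\text{on }X.
\]
As $\lambda\to\infty$, all derivatives of $W_\lambda$ tend to zero uniformly on $X$, and all derivatives of $w_\lambda$ tend to zero uniformly on $X\cap\{\rho\le-2\eps\}$.
\end{proposition}

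\begin{proof}
{\bf Step 1. Modes concentrated on the surfaces $\rho=s$.} Choose coordinates $(\rho,z)$ centered at $q$, with $z\in\R^d$ constant on the integral curves of the Lorentzian gradient of $\rho$. In dual variables $(\xi,\zeta)$,
\[
p=\alpha\,\big(\xi^2+p_1(\rho,z,\zeta)\big),
\]
with $\alpha>0$ and $p_1$ a Lorentzian form. Since $d\ge2$, $p_1$ takes positive values. Hamilton--Jacobi theory gives a smooth real $\theta(s,z)$ near the origin with $p_1(s,z,d_z\theta)=1$. Set $\vartheta=d_z\theta(\rho,z)$. Then
\begin{equation}\label{eq:frame}
g^*(d\rho,\vartheta)=0,\qquad p(d\rho)=p(\vartheta)=\alpha.
\end{equation}

There is a complex function $\Xi_s(\rho,z)$, smooth in $(s,\rho,z)$, with
\[
\Xi_s=i\theta(s,z)\ \text{ and }\ \partial_\rho\Xi_s=1\ \text{ on }\rho=s,\qquad p(d\Xi_s)=O(|\rho-s|^\infty).
\]
Indeed, the equation holds on $\rho=s$ by \eqref{eq:frame}. As $\partial_\rho\Xi_s\neq0$, its $\rho$-derivatives determine the remaining Taylor coefficients one after another, and Borel's lemma applies.

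Set $\varphi(\rho)=e^{\kappa\rho}$ and $\Phi_s=\varphi(s)+\varphi'(s)\Xi_s$. Then
\begin{equation}\label{eq:mu}
\re\Phi_s=\varphi(\rho)-(\rho-s)^2\mu_s(\rho,z),
\end{equation}
with $\mu$ smooth in all variables. At the origin $2\mu=\kappa^2-\kappa\re\partial_\rho^2\Xi$. Fix $\kappa>0$ so that this is positive. Then fix $c,\delta>0$ so that everything is defined, and $\mu\ge c$, for $|s|,|\rho|,|z|\le3\delta$. Define $X=\{|\rho|,|z|<\delta\}$ and $X'=\{|\rho|,|z|<2\delta\}$.

The transport operator of $\Phi_s$ has a nonzero coefficient of $\partial_\rho$ on $\rho=s$. So the transport equations can also be solved to infinite order there. Borel summation in $1/\lambda$ gives amplitudes $a_s$, bounded in $C^\infty$ in $(s,\rho,z)$ uniformly in $\lambda\ge1$, with $a_s=1$ on $\rho=s$, so that every derivative of $e^{-\lambda\Phi_s}P(e^{\lambda\Phi_s}a_s)$ is
\[
O\big(\lambda^2|\rho-s|^N+\lambda^{-N}\big)\quad\text{for all }N.
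\]
With $\varphi_0=\varphi(-3\eps/2)$, define
\[
v_s=e^{\lambda(\Phi_s-\varphi_0)}a_s,\qquad E=e^{\lambda(\varphi(\rho)-\varphi_0)}.
\]
Call a family of functions {\bf moderate} when each of its derivatives is $O(\lambda^NE)$ for some $N$, and {\bf negligible} when each is $O(\lambda^{-N}E)$ for all $N$. By \eqref{eq:mu}, $v_s$ is moderate and $Pv_s$ is negligible on $X'$, uniformly in $s$. The function $\psi$ is negligible too, since $E$ is exponentially large on its support.

\medskip
{\bf Step 2. A sum whose gradient is spacelike off thin slabs.} Set
\[
h^2=\frac{4\log\lambda}{c\lambda},\qquad v=\sum_{s\in h\mathbb Z,\ |s|\le3\delta}v_s,\qquad w_0=\re v.
\]
Then $w_0$ is moderate and $f_0=Pw_0-\psi$ is negligible. Call the points of $h\mathbb Z$ nodes, and those of $h(\mathbb Z+\frac12)$ midpoints. We claim that there are $C_0$ and $N$ so that, for large $\lambda$,
\begin{equation}\label{eq:spacelike}
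p(dw_0)\ge\lambda^{-N}E^2\quad\text{on }X'\cap\{|\rho-\bar s|\ge C_0h^2\text{ for all midpoints }\bar s\}.
\end{equation}

At a point of $X'$, denote by $s$ the node nearest to $\rho$, by $s'$ the second nearest, and by $\bar s$ their midpoint. Write
\[
v=v_s(1+Q+R),\qquad Q=v_{s'}/v_s.
\]
Any other node $s''$ has $|\rho-s''|\ge h\ge2|\rho-s|$. As $\mu_{s''}-\mu_s=O(|s''-s|)$, for large $\lambda$,
\[
(\rho-s'')^2\mu_{s''}-(\rho-s)^2\mu_s\ \ge\ \tfrac c2(\rho-s'')^2.
\]
Summing over $s''$ and using the value of $h$ yields $R=O(\lambda^{-2})$ and $dR=O(\lambda^{-1})$.

Next, $(\rho-s')^2-(\rho-s)^2=2h|\rho-\bar s|$, while $\mu_{s'}-\mu_s$, $a_s-1$ and $a_{s'}-1$ are $O(h)$. Therefore
\[
\log|Q|\ \le\ -2c\lambda h|\rho-\bar s|+C\lambda h^3.
\]
Choose $C_0$ with $2cC_0\ge C+2$. Note that $\lambda^{-1/2}\ll\lambda h^3\ll1$. For $|\rho-\bar s|\ge C_0h^2$ we get
\[
|Q|\le1-\lambda h^3,\qquad |1+Q+R|\ge\lambda h^3/2,\qquad dQ=O(\lambda h).
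\]
The last bound holds because $d(\Phi_{s'}-\Phi_s)=O(h)$. Since $h^{-2}=o(\lambda)$,
\[
\frac{dv}{v}=\lambda\,d\Phi_s+O(h^{-2})=\lambda\varphi'(\rho)\big(d\rho+i\vartheta+o(1)\big).
\]
So $dw_0=\lambda\varphi'\big((\re v)\,d\rho-(\im v)\,\vartheta+o(|v|)\big)$. By \eqref{eq:frame},
\[
p(dw_0)=\alpha\lambda^2\varphi'^2|v|^2\,(1+o(1)).
\]
Finally $|v|\ge\lambda h^3|v_s|/2$, and $|v_s|/E$ is bounded below by a power of $\lambda$ because $\lambda(\rho-s)^2=O(\log\lambda)$. This proves \eqref{eq:spacelike}.

\medskip
{\bf Step 3. Solve exactly in the slabs.} Choose $\chi_0\in C_c^\infty(X')$ equal to $1$ near $\overline X$, and $\chi\in C_c^\infty(]-3,3[)$ equal to $1$ near $[-2,2]$, both real. For each midpoint $\bar s$ set
\[
\chi_{\bar s}=\chi\Big(\frac{\rho-\bar s}{C_0h^2}\Big),\qquad e_{\bar s}=G^+(\chi_0\chi_{\bar s}f_0),
\]
with $G^+$ the forward Green operator of $P$. For large $\lambda$ the slabs $\supp\chi_{\bar s}$ are disjoint.

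The key point is that $\lambda h^2=O(\log\lambda)$. Hence $E$ varies only by a fixed power of $\lambda$ across each slab. The continuity of $G^+$ in (A3) then shows that $\chi_{\bar s}e_{\bar s}$ is negligible, uniformly in $\bar s$. Define on $X$
\[
w_1=w_0-\sum_{\bar s}\chi_{\bar s}e_{\bar s},\qquad f_1=Pw_1-\psi.
\]
Then $w_1$ is moderate and satisfies \eqref{eq:spacelike} on $X$ with a larger $N$. The error $f_1$ is negligible, and it vanishes where $|\rho-\bar s|\le2C_0h^2$ for some $\bar s$.

\medskip
{\bf Step 4. Absorb the error in a real potential.} Define $\ell=-f_1/(2p(dw_1))$ on $\supp f_1$, and $\ell=0$ elsewhere. By Step 3, $\ell$ is smooth and each of its derivatives is $O(\lambda^{-\infty}E^{-1})$. With $P'$ denoting $P$ without its term of order zero, Leibniz' rule gives
\[
P(\ell w_1^2)=2\ell\,p(dw_1)+w_1b,\qquad b=w_1P\ell+2\ell P'w_1+4g^*(d\ell,dw_1).
\]
Every derivative of $b$ and of $\ell w_1$ is $O(\lambda^{-\infty})$. Set
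\[
w_\lambda=w_1(1+\ell w_1),\qquad W_\lambda=-\frac{b}{1+\ell w_1}.
\]
Then $Pw_\lambda=\psi+w_1b=\psi-W_\lambda w_\lambda$, and $W_\lambda=O(\lambda^{-\infty})$ with all derivatives. The function $w_\lambda$ is moderate, and $E$ is exponentially small on $\{\rho\le-2\eps\}$.
\end{proof}

\subsection{Proof of the Generic Holmgren Theorem}

Suppose that $P$ is stable. The case $p(d\rho(q))<0$ is classical finite speed, so suppose that $p(d\rho(q))>0$. If $q\in\supp u$, then $\rho|_{\supp u}$ has a local maximum at $q$.

Make the maximum strict by subtracting a quadratic function. Approximate $\rho$ in $C^1$ by a smooth function, which has a local maximum on $\supp u$ at a nearby point. Make that maximum strict too. After renaming, $\rho$ is smooth, $p(d\rho(q))>0$, $q\in\supp u$, $\rho(q)=0$, and $\rho<0$ on $\supp u\setminus\{q\}$ near $q$.

Take $X$ from Proposition \ref{prop:sideways} for $P^t$. Choose $\chi\in C_c^\infty(X)$ with small support, equal to $1$ on an open neighborhood $U$ of $q$. There is an $\eps>0$ so that the compact set $C=\supp d\chi\cap\{\rho\ge-3\eps\}$ misses $\supp u$. Choose $A,B\in\mathscr B$ with $\supp\chi\subset B$, $Pu=0$ near $\overline B$, and $C\subset A\subset B\setminus\supp u$.

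For real $\psi\in C_c^\infty(U\cap\{\rho>-\eps\})$, the proposition gives
\[
(P^t+W_\lambda)(\chi w_\lambda)=\psi+[P^t,\chi]w_\lambda.
\]
Multiplying $W_\lambda$ by a fixed cutoff equal to $1$ on $\supp\chi$, we may suppose that $W_\lambda\to0$ in $C^\infty(\caL)$. A fixed cutoff in $\rho$ splits the commutator into a term supported in $C$ and a term $r_\lambda$ supported in $\{\rho\le-2\eps\}$. The latter tends to zero in $C_c^\infty(B)$.

Pairing with the distributions admissible in \eqref{eq:m} yields $m(P+W_\lambda)\le\|r_\lambda\|_n\to0$. By Lemma \ref{lem:criterion}, $\la u,\psi\ra=0$. So $u=0$ near $q$, a contradiction. \qed

\section{Null chords}\label{sec:chords}

\begin{proof}[\bf Proof of the Null Chord Theorem]
Suppose that $P$ is stable. Denote the segment by $\sigma$, and fix a point $q$ in its interior. Choose $A\subset B$ in $\mathscr B$ so that $\sigma\subset B$, $Pu=0$ near $\overline B$, $A$ contains the endpoints, and $u=0$ on $A$.

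\medskip
{\bf Step 1. A box at $q$.} Near $q$ choose a real solution of $p(d\phi)=0$ whose gradient $\nabla\phi(q)$ is nonzero and tangent to $\sigma$. Choose coordinates $(s,z)$ centered at $q$ with $2\nabla\phi=\partial_s$. The lines $z=\text{const}$ are null geodesics, and $\pm d\phi$ lifts them to bicharacteristics.

Set $R_j=\{|s|<j\delta,\ |z|<\delta'\}$. Since $\sigma$ is an embedded arc, we can choose $\delta$ and then $\delta'$ so that $\overline{R_3}\subset B$ and the following holds. For each $|z|<\delta'$, the two pieces of geodesic that start at $s=\pm2\delta$ and run away from $R_1$ can be followed through $|s|=3\delta$ and on into $A$, without leaving $B\setminus\overline{R_1}$. No assumption on conjugate points is needed.

Fix a real $\psi\in C_c^\infty(R_1)$ and an integer $n$. Choose $\delta''<\delta'$ with $|z|<\delta''$ on $\supp\psi$. Below, an {\bf amplitude} is a family of functions depending on $\lambda\ge1$, bounded in $C^\infty(\overline{R_3})$, and supported in $|z|\le\delta''$. Choose $\chi(s)\in C_c^\infty(]-3\delta,3\delta[)$ equal to $1$ for $|s|\le2\delta$.

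\medskip
{\bf Step 2. Nothing enters or leaves the box at high frequency.} Consider the Banach space
\[
\mathcal Y=\{u'\in H^{-n}(B):\ u'=0\text{ on }A,\ \ Pu'=0\text{ on }B\setminus\overline{R_1}\}.
\]
For $u'\in\mathcal Y$, propagation of singularities shows that $\pm d\phi\notin\WF(u')$ over $R_3\setminus R_2$. So for any amplitude $b$ and $j=1,2$,
\[
\la u',[P^t,\chi](e^{ij\lambda\phi}b)\ra=O(\lambda^{-\infty}).
\]
By the Banach--Steinhaus theorem this is uniform on the unit ball of $\mathcal Y$.

Suppose that $W$ is supported in $R_1$ and $u'$ is admissible in \eqref{eq:m} for $P+W$. Then $u'$ is in that unit ball. Testing its equation with $\chi e^{ij\lambda\phi}b$ gives, uniformly in $u'$ and $W$,
\begin{equation}\label{eq:test}
\la u',\ \chi P^t(e^{ij\lambda\phi}b)+We^{ij\lambda\phi}b\ra=O(\lambda^{-\infty}),\qquad j=1,2.
\end{equation}

\medskip
{\bf Step 3. A resonant potential.} One has $P^t(e^{i\tau\phi}b)=e^{i\tau\phi}(i\tau\mathcal Tb+P^tb)$, where $\mathcal T=\partial_s+c$ with $c$ smooth and real. Choose a real solution of $\mathcal Ta_0=0$, supported in $|z|\le\delta''$ and nonzero on $\supp\psi$. Integrating the transport equations in $s$ gives an amplitude $a=a_0+O(1/\lambda)$ with $P^t(e^{i\lambda\phi}a)=O(\lambda^{-\infty})$. For an integer $k\geq\max(n,1)$ set
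\[
W=2\lambda^{-k}\,\frac{\psi}{a_0}\cos\lambda\phi,\qquad r=\frac{\psi a}{a_0}=\psi+O(1/\lambda).
\]
Then $We^{i\lambda\phi}a=\lambda^{-k}r(1+e^{2i\lambda\phi})$. Equation \eqref{eq:test} with $j=1$ yields
\begin{equation}\label{eq:first}
\la u',r\ra+\la u',re^{2i\lambda\phi}\ra=O(\lambda^{-\infty}).
\end{equation}

The transport equations also give an amplitude $b$, of size $O(1/\lambda)$ in $C^\infty$, with $P^t(e^{2i\lambda\phi}b)=re^{2i\lambda\phi}+O(\lambda^{-\infty})$. Equation \eqref{eq:test} with $j=2$ yields
\[
|\la u',re^{2i\lambda\phi}\ra|\ \le\ \|We^{2i\lambda\phi}b\|_n+O(\lambda^{-\infty})=O(\lambda^{n-k-1}).
\]
With \eqref{eq:first}, this proves $m(P+W)=O(1/\lambda)$. Also $\|W\|_{C^{k-1}}=O(1/\lambda)$.

Let $k\to\infty$, choosing $\lambda=\lambda_k$ large enough. This gives $W_k\to0$ in $C^\infty(\caL)$ with $m(P+W_k)\to0$. By Lemma \ref{lem:criterion}, $\la u,\psi\ra=0$. Hence $u=0$ on $R_1$.
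\end{proof}

\section{Solutions with prescribed zeros}\label{sec:converse}

\subsection{A duality theorem}

The first result needs no genericity.

\begin{proposition}\label{prop:duality}
Suppose that $P$ is any wave operator, $\hh\Omega=\nn\Omega=\Omega$, and $\caO\Subset\Omega$ is open. There is a compact $L\subset\Omega$ with the following property. If $\nu\in\mathcal E'(\caL)$ annihilates all smooth solutions of $Pu=0$ on $\caL$ that vanish on $\caO$, then
\[
\nu=f+P^tw,\qquad\text{with }\supp f\subset L\text{ and }w\in\mathcal E'(\caL).
\]
\end{proposition}

\begin{proof}
By Theorem \ref{thm:GH} the components of $\Omega$ are globally hyperbolic. So $\Omega$ has its own time function $\tau$, as in (A1), and its own Green operators $G_\Omega^\pm$. Set $G_\Omega=G^+_\Omega-G^-_\Omega$ and $G=G^+-G^-$.

\medskip
{\bf Step 1. A reproducing formula in $\Omega$.} Choose a smooth $\chi=\chi(\tau)$ equal to $0$ for $\tau\le0$ and to $1$ for $\tau\ge1$. If $v$ is a smooth solution on $\Omega$, then
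\[
G_\Omega^+[P,\chi]v=\chi v,\qquad G_\Omega^-[P,\chi]v=(\chi-1)v.
\]
So $v=G_\Omega[P,\chi]v$. The values on $\caO$ depend only on the source near the compact set $(J^+_\Omega(\overline\caO)\cup J^-_\Omega(\overline\caO))\cap\{0\le\tau\le1\}$. Choose $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near that set. Define $Q=\zeta[P,\chi]$ and $L=\supp\zeta$. Then
\begin{equation}\label{eq:reproduce}
v=G_\Omega Qv\quad\text{on }\caO.
\end{equation}

\medskip
{\bf Step 2. The two propagators differ by a smoothing operator.} Denote by $L^2(L)$ the square integrable functions supported in $L$. For $f\in L^2(L)$, the function $S^+f=(G^+f)|_\Omega-G^+_\Omega f$ solves the homogeneous equation on $\Omega$. We claim that it is smooth.

Consider an inextendible null geodesic $\sigma$ of $\caL$ that meets $\Omega$. Since $\nn\Omega=\Omega$, the set $\sigma\cap\Omega$ is connected. It is an inextendible causal curve of $\Omega$, so it contains a point $y$ with $\tau(y)<\min_L\tau$. Then $G_\Omega^+f=0$ near $y$. By connectedness, the entire past of $y$ on $\sigma$ misses $L$. By (A4), $G^+f$ is microlocally smooth at the covectors over $y$ tangent to $\sigma$. Propagation of singularities extends this smoothness of $S^+f$ along $\sigma\cap\Omega$, proving the claim.

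The same holds for $G^-$. So $Sf=(Gf)|_\Omega-G_\Omega f$ is a smooth solution on $\Omega$. By the closed graph theorem, $S:L^2(L)\to C^\infty(\Omega)$ is continuous. Therefore $QS$ is compact on $L^2(L)$.

\medskip
{\bf Step 3. A Fredholm equation.} The range $\mathcal R$ of $I+QS$ is closed and of finite codimension. Choose a basis $e_1,\dots,e_N$ of $\mathcal R^\perp$, and a bounded $M$ on $L^2(L)$ with $(I+QS)M=I$ on $\mathcal R$. Define
\[
\Pi=Q-QSMQ.
\]
It maps $C^\infty(\caL)$ continuously to the smooth functions supported in $L$.

Suppose that $u$ is a smooth solution on $\caL$ with $Qu\in\mathcal R$. Then $\Pi u=MQu$, so $(I+QS)\Pi u=Qu$. Applying \eqref{eq:reproduce} to $S\Pi u$ and to $u$ gives, on $\caO$,
\[
G\Pi u=G_\Omega\Pi u+S\Pi u=G_\Omega(I+QS)\Pi u=G_\Omega Qu=u.
\]
Thus $u-G\Pi u$ is a smooth solution that vanishes on $\caO$, and $\nu$ annihilates it.

\medskip
{\bf Step 4. End of proof.} On smooth solutions, the linear form $\la\nu,u-G\Pi u\ra$ vanishes whenever all $(Qu,e_j)_{L^2}$ vanish. So it equals $\sum c_j(Qu,e_j)_{L^2}$ for some constants $c_j$. Define
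\[
\la f,v\ra=\la\nu,G\Pi v\ra+\sum c_j(Qv,e_j)_{L^2},\qquad v\in C^\infty(\caL).
\]
This is a distribution supported in $L$, and $\nu-f$ annihilates all smooth solutions. In particular it annihilates the range of $G$ on $C_c^\infty(\caL)$. In terms of the Green operators $G_*^\pm$ of $P^t$, this says that
\begin{equation}\label{eq:w}
w:=G_*^+(\nu-f)=G_*^-(\nu-f).
\end{equation}
The support of $w$ lies in both the future and the past of a compact set. So it is compact, and $P^tw=\nu-f$.
\end{proof}

\begin{corollary}\label{cor:rays}
With $P,\Omega,\caO,L$ as in Proposition \ref{prop:duality}, suppose that all smooth solutions vanishing on $\caO$ vanish at $q$. Then every null geodesic through $q$ meets $L$.
\end{corollary}

\begin{proof}
Take $\nu=\delta_q$. If a null geodesic through $q$ missed $L$, then by (A4), $w=G_*^+\delta_q-G_*^+f$ would be singular along its whole future half. But $w$ has compact support.
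\end{proof}

This upper bound on $Z_\caO$ holds for every wave operator. It leaves room for lacunas as in Example \ref{ex:special}.

\subsection{Absence of lacunas}

The remaining points are excluded by applying the Null Chord Theorem to the transposed operator.

\begin{theorem}\label{thm:converse}
Suppose that $P^t$ is stable, $\Omega$ is saturated, and $\caO\Subset\Omega$ is open. For each $q\notin\Omega$ there is a smooth solution of $Pu=0$ on $\caL$ with $u=0$ on $\caO$ and $u(q)\ne0$.
\end{theorem}

\begin{proof}
Suppose not. Proposition \ref{prop:duality} gives $P^tw=\delta_q-f$, with $\supp f\subset L$ and $Y=\supp w$ compact. Set $F=\caL\setminus\Omega$. Then $q\in Y\cap F$. We show that $Y$ contains half of an inextendible causal curve, which is impossible.

\medskip
{\bf Step 1. Two kinds of points.} Denote by $U^+$ (resp.\ $U^-$) the set of $y\notin L$ such that no past (resp.\ future) null geodesic from $y$ meets $L$. These sets are open, since $L$ is compact. We claim that each $y\in Y\cap F$ lies in exactly one of them.

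First, every null geodesic through $y$ meets $L$. A geodesic that misses $L$ also misses $q$, by Corollary \ref{cor:rays}. So $P^tw=0$ near it, and $w=0$ near its remote ends. The Null Chord Theorem for $P^t$ shows that it misses $Y$.

Second, no null geodesic meets $L$ on both sides of $y$, since $y\notin\Omega=\nn\Omega$.

The null lines at $y$ form a sphere $S^{d-1}$. It is thus the disjoint union of two closed sets: the lines whose geodesics meet $L$ in the future, and those whose geodesics meet $L$ in the past. Since $d\ge2$ the sphere is connected, so exactly one of these sets is empty. This proves the claim.

By \eqref{eq:w} the situation is symmetric under time reversal. So suppose that $q\in U^+$.

\medskip
{\bf Step 2. In $U^+$, the support spreads along null geodesics.} Suppose that $N\subset U^+$ is open and causally convex. Suppose that $a\in Y\cap N$, and that $b\in N$ lies on a future null geodesic from $a$. Then
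\begin{equation}\label{eq:spread}
b\in Y,\quad\text{provided that the complete geodesic does not contain }q.
\end{equation}
Indeed, the past half of the geodesic from $b$ misses $L\cup\{q\}$ and eventually leaves $Y$. If $b\notin Y$, the Null Chord Theorem would give $a\notin Y$.

\medskip
{\bf Step 3. It fills the local future.} Denote by $\Lambda$ the union of the null geodesics through $q$. It is the image of a $d$-dimensional cone under the exponential map, so has measure zero. We claim that for $a\in N$,
\begin{equation}\label{eq:fill}
a=q\ \text{ or }\ a\in Y\setminus\Lambda\quad\Longrightarrow\quad I^+(a)\cap N\subset Y.
\end{equation}
As $Y$ is closed, it suffices to treat $b\in(I^+(a)\cap N)\setminus\Lambda$. Follow a future null geodesic from $a$ to its last point $a'$ in $J^-(b)$. Then $a'\in N$. By (A1), either $a'=b$ or a null geodesic joins $a'$ to $b$.

If $a\in Y\setminus\Lambda$, then $a'\in Y$ by \eqref{eq:spread}. If $a=q$, then $G_*^+\delta_q$ is singular at $a'$, while $G_*^+f$ is smooth on $U^+$, by (A4). So again $a'\in Y$. Since $b\notin\Lambda$, \eqref{eq:spread} gives $b\in Y$, proving \eqref{eq:fill}.

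Denote by $Y_0$ the closure of the interior of $Y$. By \eqref{eq:fill}, $q\in Y_0$. Every $y\in Y_0\cap N$ is a limit of points of $Y\setminus\Lambda$. So \eqref{eq:fill} also gives $I^+(y)\cap N\subset Y$, and therefore
\begin{equation}\label{eq:future}
J^+(y)\cap N\subset Y_0\qquad\text{for }y\in Y_0\cap N.
\end{equation}

\medskip
{\bf Step 4. End of proof.} Since $q\notin\Omega=\ff\Omega$, there is a future inextendible causal curve $c:[0,\infty[\,\to F$ with $c(0)=q$. The set of $s$ with $c([0,s])\subset Y_0$ is closed and contains $0$.

For such an $s$, the set $c([0,s])$ is connected, lies in $Y\cap F$, and contains $q$. By Step 1 it lies in $U^+$. Apply \eqref{eq:future} in a causally convex neighborhood of $c(s)$ inside $U^+$. It shows that $c$ stays in $Y_0$ a little longer.

Thus all of $c$ lies in the compact set $Y$. This is a contradiction, since $t$ is unbounded on $c$.
\end{proof}

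\section{Domains of determinacy and double cones}\label{sec:end}

\begin{proof}[\bf Proof of the Hull Theorem]
By Lemma \ref{lem:baire} it suffices to treat $P$ such that $P$ and $P^t$ are stable.

(i) The set $\caL\setminus\supp u$ is fixed by $\ff$ by Lemma \ref{lem:basic}. It is fixed by $\hh$ by the Generic Holmgren Theorem and Lemma \ref{lem:tube}. It is fixed by $\nn$ by the Null Chord Theorem.

(ii) The smooth solutions that vanish on $\caO$ form a Fr\'echet space. Choose a countable dense subset $\{q_j\}$ of $\caL\setminus\Omega$. By Theorem \ref{thm:converse}, each condition $u(q_j)=0$ defines a proper closed subspace. By Baire's theorem, some $u$ lies in none of them.

(iii) Suppose that $\caO\supset K$ is open. By (i), every solution vanishing on $\caO$ vanishes on the open set $\widehat\caO$. So $\widehat K\subset\widehat\caO\subset Z_\caO$, and hence $\widehat K\subset Z_K$.

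Conversely, suppose that $\Omega\supset K$ is saturated. Choose an open $\caO$ with $K\subset\caO\Subset\Omega$. By (ii), $Z_K\subset Z_\caO\subset\Omega$. Hence $Z_K\subset\widehat K$.
\end{proof}

The proof shows that $Z_K$ is unchanged when $H^2_{loc}$ is replaced by $C^\infty$ or by $\mathcal D'$ in its definition.

\begin{proof}[\bf Proof of Corollary \ref{cor:arcs}]
(i) Double cones are causally convex, so $\ff\mathbb D$ is saturated by Lemma \ref{lem:basic}.

(ii) For $T'>T$ set
\[
\Omega_{T'}=\{(t,x):\ |t|<\dist(x,\Sigma\setminus B(x_0,T'))\}.
\]
This open set contains $\gamma$ and is causally convex. Its complement is a union of inextendible causal curves. So it is saturated. The intersection of the $\Omega_{T'}$ is the set in the statement, which therefore contains $\widehat\gamma$.

Conversely, a saturated $\Omega\supset\gamma$ contains $[-T',T']\times\{x_0\}$ for some $T'>T$. For $x\in B(x_0,T')$, choose a geodesic $c:[0,1]\to\Sigma$ from $x_0$ to $x$ of length $l<T'$. Choose a smooth $\theta:[-T',T']\to[0,1]$ with $\theta(\pm T')=0$, $\theta(0)=1$, and $l|\theta'|<1$. The timelike homotopy $(t,c(\sigma\theta(t)))$ reaches $(0,x)$. So $\{0\}\times B(x_0,T')\subset\Omega$. Every inextendible causal curve through a point of $\Omega_{T'}$ meets this ball. Hence $\Omega_{T'}\subset\ff\Omega=\Omega$.
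\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:conformal}]
Set $\phi=e^{(d-1)\omega/2}$ and $V_\phi=-\phi^{-1}\Box_g\phi$. Then
\[
\Box_{e^{2\omega}g}u=\phi^{-(d+3)/(d-1)}(\Box_g+V_\phi)(\phi u).
\]
Multiplication by $\phi$ preserves supports, and $\Box_g+V_\phi$ is its own transpose. So it suffices to show that $\Box_g+V_\phi$ is stable for generic $\omega$.

As in Lemma \ref{lem:baire}, all the functions $\omega\mapsto m(\Box_g+V_\phi)$ are continuous at the points of one residual set. Fix such a point, a set $B\in\mathscr B$, and a sequence $W_j\to0$. Choose a real $\chi\in C_c^\infty(\caL)$ equal to $1$ near $\overline B$. Solve $(\Box_g+V_\phi+\chi W_j)\phi_j=0$, with $\phi_j=\phi$ at times before $\supp\chi$. Energy estimates give $\phi_j\to\phi$ in $C^\infty$.

The functions $\tilde\phi_j=\phi+\chi(\phi_j-\phi)$ are positive for large $j$ and converge to $\phi$. On $B$ one has $V_{\tilde\phi_j}=V_\phi+W_j$. Hence $m(\Box_g+V_\phi+W_j)\to m(\Box_g+V_\phi)$.
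\end{proof}

\appendix
\section{Standard facts on globally hyperbolic spacetimes}\label{app}

$I^\pm$ and $J^\pm$ denote timelike and causal futures and pasts. A subscript $\Omega$ means that only curves in $\Omega$ are used. A spacetime is {\bf globally hyperbolic} when it is strongly causal and all the sets $J^+(a)\cap J^-(b)$ are compact. Causal curves are locally Lipschitz. Transposes, and pairings of functions, use the volume density of $g$.

\medskip
{\bf (A1) Splitting and causality} \cite{BS,Minguzzi}. One can write $\caL=\R\times\Sigma$ and $g=\beta(-dt^2+\mathsf g_t)$, with $\beta>0$ and $\mathsf g_t$ Riemannian. The function $t$ takes every real value on every inextendible causal curve.

For compact $C$, the sets $J^\pm(C)$ are closed. The sets $J^+(C)\cap J^-(C)$ and $J^\pm(C)\cap\{t_1\le t\le t_2\}$ are compact. Every point has arbitrarily small causally convex open neighborhoods. Every point of $J^-(b)\setminus I^-(b)$ other than $b$ is joined to $b$ by a null geodesic.

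\medskip
{\bf (A2) Limit curves} \cite{Minguzzi}. Parameterize inextendible causal curves by $t$. A sequence of them that all meet a fixed compact set has a subsequence converging locally uniformly to an inextendible causal curve.

\medskip
{\bf (A3) Green operators} \cite{BGP,Baer}. A wave operator has unique forward and backward Green operators $G^\pm$. They are continuous from $C_c^\infty$ to $C^\infty$ and from $\mathcal E'$ to $\mathcal D'$. They satisfy $PG^\pm f=f$, $G^\pm Pf=f$, and $\supp G^\pm f\subset J^\pm(\supp f)$. They extend, with the same properties, to sources on whose support $\pm t$ is bounded below. The transpose of $G^\pm$ is the Green operator $G_*^\mp$ of $P^t$.

\medskip
{\bf (A4) Singularities} \cite[Sections 6.1 and 6.5]{DH}. Where $Pu=0$, the set $\WF(u)$ consists of null covectors and is invariant under the bicharacteristic flow.

Consequently, for $f\in\mathcal E'$, a null covector at $y$ is not in $\WF(G^+f)$ if the past half of its geodesic, including $y$, misses $\supp f$. The set $\WF(G^+\delta_q)$ contains all null covectors tangent to the future null geodesics issuing from $q$.

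\end{document}
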